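\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Le}{Lemma}[section]
\newtheorem{Rem}{Remark}[section]
\newcommand{\eps}{\varepsilon}
\newcommand{\B}{\mathcal B}
\newcommand{\NN}{\mathcal N}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\vol}{vol}

\title{Second moments of $L$-series of holomorphic cusp forms on the critical line: beyond the Weyl barrier for large level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bykovskii and Frolenkov evaluated the second moment of $L_f(1/2+it)$ over cusp forms of weight $2k$ and level $N$ with an error of about $k^{-1}|t|/N$. For $|t|\ge N^{1+\eta}$ we reduce this to $k^{-1}(|t|/N)^{2/3-\delta}$, apart from a small term that cannot be omitted. We also show that, for every weight and almost all levels, the error tends to zero in the range $|t|\le(k^{3/2}N)^{1+\delta}$.
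\end{abstract}

\section{Introduction}

Let $O_{2k}(N)$ be an orthonormal basis, for the Petersson product, of the space of holomorphic cusp forms of weight $2k\ge2$ on $\Gamma_0(N)$. Write $e(x)=\exp(2\pi ix)$ and
\[
f(z)=\sum_{m\ge1}\rho_f(m)e(mz),\qquad L_f(s)=\sum_{m\ge1}\frac{\rho_f(m)}{m^{s+k-1/2}}.
\]
We study the remainder $V_1$ in the formula
\[
M_{2k}(N;t):=\frac{\Gamma(2k-1)}{(4\pi)^{2k-1}}\sum_{f\in O_{2k}(N)}\bigl|L_f(\tfrac12+it)\bigr|^2
=W_{2k}(N;t)+(-1)^k\delta_{1,N}U_{2k}(t)+V_1(k,N;t).
\]
Here $\delta_{1,N}$ is the Kronecker symbol and, with Euler's constant $\gamma_0$,
\[
W_{2k}(N;t)=\log\frac N{4\pi^2}+2\gamma_0+2\Re\frac{\Gamma'}{\Gamma}(k+it),\qquad
U_{2k}(t)=2\Re\left(\frac{\zeta(1+2it)}{(2\pi)^{2it}}\frac{\Gamma(k+it)}{\Gamma(k-it)}\right).
\]
Bykovskii and Frolenkov \cite[Theorem 1.1]{BF} proved that
\begin{equation}\label{old}
V_1(k,N;t)\ll_\eps\frac{1+|t|}{kN}\bigl(kN(1+|t|)\bigr)^\eps .
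\end{equation}
We prove the following two theorems.

\begin{Th}\label{T1}
For every $\eta>0$ there is $\delta>0$ such that, for all positive integers $k,N$ and all real $t$ with $|t|\ge N^{1+\eta}$,
\[
V_1(k,N;t)\ll_{\eta,\eps}\frac1k\left(\frac{|t|}N\right)^{2/3-\delta}+\frac{N^\eps}{k^{1/3}N^{1/2}}.
\]
\end{Th}

\begin{Th}\label{T2}
There is an absolute constant $\delta>0$ such that, for all $k\ge1$, $Q\ge1$ and all real $t$ with $|t|\le(k^{3/2}Q)^{1+\delta}$,
\[
\frac1Q\sum_{Q\le N<2Q}|V_1(k,N;t)|\ll(kQ)^{-\delta}.
\]
\end{Th}

The second term in Theorem \ref{T1} cannot be omitted (Remark \ref{sharp}). For fixed weight, \eqref{old} gives an asymptotic formula only when $|t|\le N^{1-\eps}$. Theorem \ref{T2} gives one at each height $|t|\le Q^{1+\delta}$ for all but $O(Q^{1-\delta/2})$ levels $N\in[Q,2Q)$, and hence for almost all prime levels.

The exponent $2/3$ and the height $k^{3/2}N$ both correspond to the Weyl bound $L_f(1/2+it)\ll(Nt^2)^{1/6+\eps}$. Indeed, a newform $f$ of weight $2k$ and level $N$, normalized by $\rho_f(1)=1$, occurs in $M_{2k}(N;t)$ with weight $\gg(kN)^{-1-\eps}$. So Theorem \ref{T1} implies, with some $\delta'=\delta'(\eta)>0$,
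\begin{equation}\label{subweyl}
L_f(\tfrac12+it)\ll_\eta(Nt^2)^{1/6-\delta'}\qquad\text{for }|t|\ge(k^{3/2}N)^{1+\eta}.
\end{equation}

Balkanova and Frolenkov \cite{BaF} obtained an analogue of \eqref{old} for the twisted moment of primitive forms of prime power level. The Weyl bound for a fixed form is due to Good \cite{Go} for $N=1$, and to Booker, Milinovich and Ng \cite{BMN} for general $N$; see also \cite{Ag,PC}. Jutila and Motohashi \cite{JM} made it uniform in the archimedean parameter for $N=1$. For a fixed form of level one, a sub-Weyl bound was announced by Holowinsky, Munshi, Sharma and Streipel \cite{HMSS}. We use none of these results. In \eqref{subweyl} the level may be as large as $|t|^{1-\eps}$.

Our starting point is the convolution formula of \cite{BF}, whose off-diagonal part we regard as a sum over $\Gamma_0(N)$. For Theorem \ref{T1} we factor each matrix into two halves and apply a form of Vinogradov's method to the resulting bilinear sums. Related decompositions occur in \cite{BI,BD}. For small weights we also use localized vectors, in the manner of \cite{Ve,Ne}. For Theorem \ref{T2} we use Fouvry's passage to the complementary divisor \cite{Fo}, and we count solutions of a determinant equation by mixing, as in \cite{EM} (compare \cite{GM}). In the one range where this fails, a Farey dissection turns the sum into a convolution on $\mathbb Z^2$, to which Weil's bound applies.

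One expects the conclusion of Theorem \ref{T2} to hold for every individual level. This follows from Theorem \ref{T1} and \eqref{old} when $k$ exceeds a fixed positive power of $N$, but we have not proved it for bounded $k$. The constants $\delta$ are effective and very small, and we do not compute them.

\section{Auxiliary statements}

Since $V_1$ is even in $t$, we take $t\ge0$. A quantity is \emph{negligible} if it is $O_B(t^{-B})$ for every $B$. For $E\ge1$, an \emph{$E$-weight} is a smooth function $w$ supported in $[1/2,2]$ with $w^{(j)}\ll_jE^j$ for all $j\ge0$. We fix a $1$-weight $w_0$ that gives a dyadic partition of unity. We also fix a smooth $\chi\ge0$ supported in $[-1,1]$ with $\chi(0)=\int\chi=1$.

Suppose that a function on $(0,\infty)^d$ has fixed compact support and derivatives of order $j$ of size $O_j(E^j)$. By Mellin inversion it is, up to $O_B(E^{-B})$, a superposition of total mass $E^{O(1)}$ of products of (boundedly dilated) $E^2$-weights. We call this \emph{separating the variables}.

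A complex measure $\mu$ on $\mathbb R^2$ is \emph{$\Delta$-regular} if $|\mu|(\B)\le\Delta^2$ for every square $\B$ of side $\Delta$. All squares are half-open and parallel to the axes.

\begin{Le}\label{poly}
Let $A,R$ be positive integers, and let $u(x)\in\mathbb R^D$ be the vector of nonconstant monomials of degree at most $R$ in $x\in\mathbb R^2$. Let $\lambda\ge1$ and $\Delta\le\lambda^{-1/A}$, and let $\mu_1,\mu_2$ be $\Delta$-regular measures on $[0,1)^2$. Suppose that a real $D\times D$ matrix $\mathsf M$ has entries $O(\lambda)$ and a minor of absolute value at least $\lambda^{200A^2}$. Then, for some $\kappa=\kappa(A,R)>0$,
\[
\mathcal I:=\iint\exp\bigl(i\,u(x)\cdot\mathsf Mu(y)\bigr)\,d\mu_1(x)\,d\mu_2(y)\ll_{A,R}\lambda^{-\kappa}.
\]
\end{Le}

\begin{proof}
We may assume that $\lambda$ is large and $\Delta=\lambda^{-1/A}$. Let $\mu=|\mu_1|$ or $|\mu_2|$, and identify $\xi\in\mathbb R^D$ with the polynomial $P=\xi\cdot u$. We first show that, for some $s=s(A,R)$,
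\begin{equation}\label{mv}
\int_{[-\lambda,\lambda]^D}\Bigl|\int e^{iP}d\mu\Bigr|^{2s}d\xi\ll\lambda^{5A^2}.
\end{equation}
It suffices to prove that, for a small $c>0$, the set of $\xi$ in this cube with $|\int e^{iP}d\mu|\ge\lambda^{-c}$ has measure $O(\lambda^{5A^2})$, and then to take $s\ge D/c$.

Choose an integer $b\asymp\Delta^{-1/(4R)}$, and subdivide the unit square $2R$ times in succession into $b^2$ equal squares. By pigeonholing, each $P$ in our set has a chain $\B_0\supset\dots\supset\B_{2R}$, with $\B_l$ of side $b^{-l}\gg\Delta^{1/2}$, such that
\[
\Bigl|\int_{\B_l}e^{iP}d\mu\Bigr|\ge\lambda^{-c}|\B_l|\qquad(0\le l\le2R).
\]
There are $O(\lambda)$ chains. Fix one, and let $\mathcal P$ be the set of polynomials attached to it. Let $\|P\|_l$ be the oscillation of $P$ on $\B_l$. This is a norm on $\mathbb R^D$, and $\|P\|_l\ll b^R\|P\|_{l+1}$. Put $\Lambda=\lambda^{3Rc}$, and call a ball of radius $\Lambda$ for $\|\cdot\|_l$ an $l$-ball.

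The Taylor coefficients of $P$ at a corner of $\B_{2R}$ are $O(\lambda)$. Those of degree at least $2A$ contribute $O(1)$ to $\|P\|_{2R}$, and there are at most $3A^2$ others. So $O(\lambda^{3A^2})$ $2R$-balls cover $\mathcal P$.

Now take an $(l+1)$-ball with centre $P_0$. Let $P_0+P_j$, $1\le j\le m$, be elements of $\mathcal P$ in it that are $\Lambda$-separated for $\|\cdot\|_l$. Since $\|P_j\|_l\ll\Lambda\Delta^{-1/4}$, each $P_j$ varies by $O(\Lambda\Delta^{1/4})=O(\lambda^{-2c})$ on subsquares of $\B_l$ of side $\asymp\Delta$, if $c$ is small. Averaging $e^{iP_0}d\mu$ over such subsquares gives a function $\psi\ll1$ with $|\int_{\B_l}\psi e^{iP_j}dx|\gg\lambda^{-c}|\B_l|$ for every $j$. We apply Cauchy's inequality and van der Corput's estimate $\int_{\B_l}e^{iP}dx\ll|\B_l|\,\|P\|_l^{-1/R}$ \cite[Proposition 2.1]{SW}. They give
\[
m^2\lambda^{-2c}\ll m+m^2\lambda^{-3c},
\]
so $m\ll\lambda^{2c}$. Thus the part of $\mathcal P$ in any $(l+1)$-ball is covered by $O(\lambda^{2c})$ $l$-balls. A $0$-ball has measure $O(\Lambda^D)$. Hence our set has measure $O(\lambda^{1+3A^2+4Rc+3RDc})$, and \eqref{mv} follows.

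Let $\mu_i^*$ be the image of $|\mu_i|^{\otimes2s}$ under $(x_j)\mapsto\sum(-1)^ju(x_j)$. Two applications of H\"older's inequality give
\[
|\mathcal I|^{4s^2}\ll\iint e^{iu\cdot\mathsf Mv}\,d\mu_1^*(u)\,d\mu_2^*(v).
\]
Replace each $\mu_i^*$ by its average over cubes of side $\lambda^{-2}$, at a cost $O(1/\lambda)$. By Fej\'er's kernel and \eqref{mv}, with $(\lambda^2,2A)$ in place of $(\lambda,A)$, the new measures have densities $O(\lambda^{40A^2})$ for large $s$. Their supports are bounded. Fix the coordinates outside the given minor and use Plancherel's theorem in the others. This gives $|\mathcal I|^{4s^2}\ll\lambda^{-1}+\lambda^{80A^2-100A^2}$.
\end{proof}

\begin{Le}\label{smooth}
For every integer $A\ge1$ there is $\kappa>0$ with the following property. Let $\lambda\ge1$ and $\Delta\le\lambda^{-1/A}$. Let $\mu_i$ be $\Delta$-regular measures in the variables $(\theta_i,\xi_i)\in\mathcal J_i\times[1/2,1]$, where $\mathcal J_1=[0,1/10]$ and $\mathcal J_2=[1/4,2]$. Put $\theta=\theta_2-\theta_1$ and
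\[
F=-\frac{\xi_1+\xi_2}\theta+\varphi\Bigl(\frac{\theta^2}{\xi_1\xi_2}\Bigr)+F_1,
\]
with $\varphi$ and $F_1$ real. Suppose that, on a fixed neighbourhood of the domain, $\varphi^{(j)}\ll_j\lambda^{j\kappa}$ for $j\ge1$, the derivatives of $F_1$ of order $j$ are $O_j(\lambda^{(j+1)\kappa-1/A})$, and a function $a$ satisfies $a\ll1$, $\nabla a\ll\lambda^\kappa$. Then $\iint ae^{i\lambda F}d\mu_1d\mu_2\ll\lambda^{-\kappa}$.
\end{Le}

\begin{proof}
Put $m=1600A^2$, $L=\lambda^{-1/(4m)}$ and $R=8m$. We take $\kappa$ small in terms of $A$. Let $\mathcal H=\det(\partial_{\theta_1}^i\partial_{\theta_2}^jF)_{1\le i,j\le m}$, and let $\mathcal H_0$ be the same determinant with $F_1=0$.

For fixed $\theta$ and $\xi_1\xi_2$, the function $\mathcal H_0$ is a polynomial of degree $m$ in $\xi_1+\xi_2$. Its leading coefficient is $\pm\theta^{-m(m+2)}\det((i+j)!)$. This is $\asymp1$, since $((i+j)!)$ is the Gram matrix of $x,\dots,x^m$ in $L^2(\mathbb R_+,e^{-x}dx)$. The map $(\xi_1,\xi_2)\mapsto(\xi_1+\xi_2,\xi_1\xi_2)$ has Jacobian $\xi_1-\xi_2$. Treating $|\xi_1-\xi_2|\le L^{1/(4m)}$ separately, we find that the set $|\mathcal H_0|\le2L^{1/2}$ has Lebesgue measure $O(L^{1/(4m)})$.

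Cover the domain by a grid of products of two squares of side $L$. The boxes with $|\mathcal H|\le L^{1/2}$ at the corner lie in the set just described. By regularity they contribute $O(L^{1/(4m)})$.

On any other box, replace $a$ by a constant and $\lambda F$ by its Taylor polynomial of degree $R$. The error in the integrand is $O(L^{1/2})$. Absorb the terms involving only one pair of variables into the measures. Rescaling to unit squares and dividing each measure by $L^2$ gives $(\Delta/L)$-regular measures, and $\Delta/L\le\lambda^{-1/(2A)}$. The matrix of mixed coefficients has entries $O(\lambda)$. Its minor for the monomials $\theta_1^i,\theta_2^j$ with $i,j\le m$ has size $\gg\lambda^mL^{m(m+1)+1/2}\gg\lambda^{m/2+1}$. So Lemma \ref{poly} applies with $2A$ in place of $A$, and the box contributes $O(L^4\lambda^{-\kappa})$.
\end{proof}

We now introduce coordinates on $G=\mathrm{PSL}_2(\mathbb R)$. Put $\mathsf n(x)=\mat1x01$, $\mathsf n^-(x)=\mat10x1$, $\mathsf a(y)=\mat{\sqrt y}00{1/\sqrt y}$, and, for $c>0$,
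\[
[x,c,\theta]=\begin{pmatrix}cx&-cx\theta-1/c\\c&-c\theta\end{pmatrix}
=\mathsf n(x)\mathsf a(c^{-2})\mathsf n^-(\theta)\mathsf w,\qquad\mathsf w=\mat0{-1}10 .
\]
We use the Haar measure $dg=c\,dc\,dx\,d\theta$. For $g_i=[x_i,c_i,\theta_i]$ we always write $p_i=c_i^2x_i$ and $\theta=\theta_2-\theta_1$. If $\theta\ne0$, multiplication gives $g_1g_2^{-1}=[x,c,y]$, where $c=c_1c_2|\theta|$ and
\begin{equation}\label{prod}
x=x_1\Bigl(1-\frac1{p_1\theta}\Bigr),\quad y=x_2\Bigl(1+\frac1{p_2\theta}\Bigr),\quad n:=c^2xy=(p_1\theta-1)(p_2\theta+1).
\end{equation}
Fix $\gamma=[x,c,y]$ with $x,y>0$. The pairs $g_1=\gamma g_2$ with $x_1,x_2>0$ are then parametrized by $p_1,p_2>0$, by $\theta_1$, and by one of the two roots $\theta$ of the last equation. We have $dg_i=dp_i\,dx_i\,d\theta_i/(2x_i)$, $d\gamma=dn\,dx\,dy/(2xy)$ and $dg_1dg_2=d\gamma\,dg_2$. Therefore
\begin{equation}\label{jac}
dg_2=\frac{dp_1\,dp_2\,d\theta_1}{2\sqrt{4np_1p_2+(p_1+p_2)^2}}=\frac{dp_2\,d\theta_1\,d\theta_2}{2|\theta(p_2\theta+1)|}.
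\end{equation}
Let $\mathcal G(q,h)$ be the set of $\gamma\in G$ such that $h\gamma$ is integral, with lower left entry divisible by $q$.

\begin{Le}\label{pairs}
Let $r\ge1$, $0<\Delta\le1$ and $J=\max(1,U,1/(qU))$. Let $\Omega$ be a set of the form $\{[x,c,\theta]:x\asymp U,\ c^2x\asymp r,\ \theta\ll1\}$. Then
\[
\sum_{\gamma\in\mathcal G(q,h)}\vol\{g_2\in\Omega:\ g_1=\gamma g_2\in\Omega,\ \theta\ll\Delta,\ p_1-p_2\ll\Delta r\}\ll h^3r^\eps\Bigl(Jr+\frac{\Delta^2r^2}q\Bigr).
\]
\end{Le}

\begin{proof}
Let $C$ be a large constant. If $r|\theta|\le C$, then \eqref{prod}, extended by continuity to $\theta=0$, gives
\begin{equation}\label{small}
\gamma_{11},\gamma_{22}\ll1,\qquad\gamma_{12}\ll U,\qquad\gamma_{21}\ll1/U.
\end{equation}
There are $O(h^3J)$ such $\gamma$, and each contributes at most $\vol\Omega\ll r$. If $r|\theta|>C$, then $x,y>0$ and $1\le n\ll\Delta^2r^2$. By \eqref{jac} the volume is $O(\Delta r/\sqrt n)$. The integer $h^2(n+1)$ is divisible by $q$, and by the divisor bound each $n$ comes from $O((hr)^\eps)$ matrices. Summing over $n$ completes the proof.
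\end{proof}

\begin{Le}\label{mixing}
Let $\Gamma\subset\Gamma_0(q)$ be a congruence subgroup, and let $g_0\in G$ satisfy $g_0^{-1}\Gamma g_0\subset\mathcal G(q,h)$. Let $w_1,w_2,w_3$ be $E$-weights. Put $J=\max_i(1,U_i,1/(qU_i))$ and $T_i=\max(q,|t_i|)$. If $X\ge T_1T_2$, then
\[
\sum_{[x,c,y]\in\Gamma g_0}\frac{x^{it_1}}{y^{it_2}}\,w_1\Bigl(\frac x{U_1}\Bigr)w_2\Bigl(\frac y{U_2}\Bigr)w_3\Bigl(\frac{c^2xy}X\Bigr)
\ll h^3JE^2\frac{X^{1+\eps}}q\left(\Bigl(\frac{T_1T_2}X\Bigr)^{1/40}+\frac1{|t_2|}\right),
\]
provided that $X/(T_1T_2)$ exceeds a sufficiently large constant.
\end{Le}

\begin{proof}
Write $X=T_1T_2Z^4$, $r_i=T_iZ$ and $\alpha=Z^{-1/10}$. Define
\begin{align*}
\Psi_1(g_1)&=x_1^{it_1}w_1(x_1/U_1)\,w_3(p_1/r_1)\,\chi(\theta_1),\\
\Psi_2(g_2)&=x_2^{it_2}\overline{w_2}(x_2/U_2)\,\chi\bigl((p_2/r_2-1)/\alpha\bigr)\,\chi\bigl((\theta_2-1)/\alpha\bigr).
\end{align*}
Right multiplication by $\mathsf a(Z^{-2})$ sends $(x_1,p_1,\theta_1)$ to $(x_1,p_1/Z^2,Z^2\theta_1)$. By \eqref{prod} and the second form of \eqref{jac}, the term of our sum indexed by $\gamma\in\Gamma g_0$ equals
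\[
2\alpha^{-2}Z^2\int_G\Psi_1(\gamma g\,\mathsf a(Z^{-2}))\overline{\Psi_2(g)}\,dg+O(E\alpha).
\]
The error occurs only for $x\asymp U_1$, $y\asymp U_2$, $n\asymp X$. Put $F_1(g)=\sum_{\gamma\in\Gamma}\Psi_1(\gamma g)$ and $F_2(g)=\sum_{\gamma\in\Gamma}\Psi_2(g_0^{-1}\gamma g)$. The integrals sum to
\[
\int_{\Gamma\backslash G}F_1(g\,\mathsf a(Z^{-2}))\overline{F_2(g)}\,dg
=\frac{\int\Psi_1\cdot\overline{\int\Psi_2}}{\vol(\Gamma\backslash G)}+O\bigl(Z^{-2/5}\|F_1\|_*\|F_2\|_*\bigr).
\]
Here $\|F\|_*=\|F\|_2+\|\partial F\|_2$, where $\partial=c^{-2}\partial_x+c\theta\partial_c-(1+\theta^2)\partial_\theta$ generates the right rotations. This is the usual decay of matrix coefficients \cite{CHH}. By Selberg's bound $\lambda_1\ge3/16$ \cite{Se}, it holds with an absolute constant.

The first term is $O(\alpha^2Er_1r_2/(q|t_2|))$, by partial integration in $x_2$. As $|t_i|\le r_i$, we have $\partial\Psi_1\ll E$ and $\partial\Psi_2\ll E/\alpha$. So Lemma \ref{pairs} with $\Delta=1$ gives
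\[
\|F_1\|_*\|F_2\|_*\ll\alpha^{-1}E^2h^3JX^\eps r_1r_2/q.
\]
To count the $\gamma$ at which the error occurs, repeat the unfolding with the $\Psi_i$ replaced by indicator functions of sets $\Omega$, and apply Cauchy's inequality and Lemma \ref{pairs}. The count is $O(h^3JX^{1+\eps}/q)$. Since $Z^2r_1r_2=X$ and $\alpha^{-3}Z^{-2/5}=\alpha$, the lemma follows.
\end{proof}

\section{The convolution formula}

Let $t\ge1$ and $\nu=2k-1$. Let $\tau$ be the divisor function, and put $\tau_{it}(n)=\sum_{ad=n}(a/d)^{it}$. Define $\tau_{N,t}(n)=\tau((n+1)/N)\tau_{it}(n)$ if $N\mid n+1$, and $\tau_{N,t}(n)=0$ otherwise. For $k\ge2$, formula (3.1) of \cite{BF} with $u\to0$ and $v=it$ reads
\begin{equation}\label{conv}
V_1=2\sum_{\substack{n\ge2\\N\mid n-1}}\tau\Bigl(\frac{n-1}N\Bigr)\frac{\tau_{it}(n)}{n^k}H_k\Bigl(\frac1n\Bigr)
+2(-1)^k\cosh(\pi t)\sum_{n\ge1}\frac{\tau_{N,t}(n)}{n^k}H_k\Bigl(-\frac1n\Bigr),
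\end{equation}
where
\[
H_k(x)=\frac{|\Gamma(k+it)|^2}{\Gamma(2k)}\,{}_2F_1(k+it,k-it;2k;x).
\]
Put $P=(1+t)^{10}N^3$, and fix a smooth $\beta$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $k=1$, formula \eqref{conv} holds with the factor $\beta(n/P)$ inserted in both sums and with an error $O(P^\eps/N)$. This is \cite[Theorem 5.1]{BF} together with the estimates of \cite[\S7]{BF}, for our choice of $P$.

For real $n\ge1$ define
\[
I_\nu(n)=\int_{-\pi}^\pi\frac{\exp\bigl(2it\arsinh(n^{-1/2}\sin\theta)-i\nu\theta\bigr)}{\sqrt{1+n^{-1}\sin^2\theta}}\,d\theta .
\]

\begin{Le}\label{formula}
For $k\ge2$,
\begin{equation}\label{V}
V_1(k,N;t)=(-1)^k\coth(\pi t)\sum_{n\ge1}\frac{\tau_{N,t}(n)}{\sqrt n}I_\nu(n)+O(e^{-t}/k).
\end{equation}
For $k=1$ the same holds with the factor $\beta(n/P)$ and the error $O(P^\eps/N)$.
\end{Le}

\begin{proof}
We use an integral representation of the kind quoted in \cite[\S8]{BF}. Put
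\[
\Phi(u)=\frac{\sin(2t\arsinh u)}{\sqrt{1+u^2}}=2tu\,{}_2F_1(1+it,1-it;\tfrac32;-u^2).
\]
We have $\int_0^{\pi/2}\sin\nu\theta\,\sin^{2j+1}\theta\,d\theta=(-1)^{k-1}\pi4^{-j-1}\binom{2j+1}{j+k}$. Termwise integration therefore gives
\[
\sinh(\pi t)\,x^kH_k(-x)=2\sqrt x\int_0^{\pi/2}\sin(\nu\theta)\,\Phi(\sqrt x\sin\theta)\,d\theta
\]
for $|x|<1$, and by continuity for $x=1$. At $x=1/n$ the integral is $I_\nu(n)/4$, because $\nu$ is odd. This gives the sum in \eqref{V}.

At $x=-1/2$, one partial integration gives $2^{-k}H_k(1/2)\ll e^{-\pi t/2}/k$. The Taylor coefficients of $H_k$ are positive, so $n^{-k}H_k(1/n)\ll(2/n)^ke^{-\pi t/2}/k$ for $n\ge2$. This bounds the first sum in \eqref{conv}.
\end{proof}

\begin{Le}\label{kernel}
Put $z=2t/\sqrt n$ and $\mathcal D=n\,d/dn$, and let $E\ge2$.
\begin{itemize}
\item[(a)] $I_\nu(n)\ll1$, and $\mathcal D^jI_\nu(n)\ll_jz(1+z)^j$ for $j\ge0$.
\item[(b)] If $\nu\ge3$ and $z\le\nu/2$, then $I_\nu(n)\ll e^{-\nu/6}z^3$.
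\item[(c)] If $z\ge\nu/10$, then $I_\nu(n)\ll z^{-1/4}(|z-\nu|+z^{1/3})^{-1/4}$.
\item[(d)] If $z\le\nu(1-1/E)$, then $I_\nu(n)\ll E/\nu$. If $z\ge\nu(1+1/E)$, then
\[
I_\nu(n)=z^{-1/2}\Re\bigl(a(n)e^{i\phi(n)}\bigr)+O(E^{O(1)}/z),
\]
where $\phi$ is real, and $\mathcal D^ja$ and $z^{-1}\mathcal D^j\phi$ are $\ll_jE^{O(j+1)}$.
\end{itemize}
\end{Le}

\begin{proof}
Part (a) follows from the definition and from $(u\,d/du)^j\Phi(u)\ll_jtu(1+tu)^j$ for $0\le u\le1$.

For (b), put $m=\min(\sqrt n,\nu/(2z))\ge\max(1,1/z)$, and move the contour to $\Im\theta=-\omega$, where $\sinh\omega=m/2$. For $|\Im u|\le1/2$ we have $|1+u^2|\ge3/4$, so $|\Im\arsinh u|\le2|\Im u|/\sqrt3$. Hence $I_\nu(n)\ll\exp(\nu(0.29-\omega))$. It remains to note that $\omega\ge\max(0.48,\log m)$.

For (c) and (d), the phase has derivative $zg(\theta)-\nu$, where
\[
g(\theta)=\frac{\cos\theta}{(1+n^{-1}\sin^2\theta)^{1/2}},\qquad g'(\theta)=-\frac{(1+n^{-1})\sin\theta}{(1+n^{-1}\sin^2\theta)^{3/2}}.
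\]
The second and third derivative tests give $I_\nu\ll z^{-1/3}$. For $z<\nu$ the first derivative test gives $I_\nu\ll(\nu-z)^{-1}$. For $z>\nu$ there are two stationary points $\pm\theta_0$, with $0<\theta_0<\pi/2$ and
\[
\sin^2\theta_0=\frac{1-\nu^2/z^2}{1+\nu^2/(4t^2)}.
\]
The second derivative there is $\asymp z\theta_0\asymp\sqrt{z(z-\nu)}$ in absolute value, and the first and second derivative tests give (c). If $z\ge\nu(1+1/E)$, then $\theta_0\gg E^{-1/2}$ and $\mathcal D^j\theta_0\ll_jE^j$. The leading term of the stationary phase expansion now gives (d).
\end{proof}

\begin{Rem}\label{sharp}
Let $N=1$ and $t=k-1/2\to\infty$. The terms $n\ge2$ of \eqref{V} contribute $O(1/k)$, by (b) and (d). For $n=1$ the only stationary point is $\theta=0$, where the phase is $-\nu\theta^3/3+O(\nu\theta^5)$. Hence $|V_1|\asymp k^{-1/3}$, which is the size of the second term in Theorem \ref{T1}.
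\end{Rem}

\section{The convolution sum for a single level}

The elements $[x,c,y]\in\Gamma_0(N)$ with $x,y>0$ are the matrices $\mat a{-b}c{-d}$ with $a,b,c,d\ge1$, $bc=ad+1$ and $N\mid c$. Here $n=c^2xy=ad$ and $x/y=a/d$. So $\tau_{N,t}(n)$ is the sum of $(x/y)^{it}$ over the elements with the given $n$. After dyadic subdivision of $x$ and $y$ we are led to the sums
\begin{equation}\label{S}
S=\sum_{[x,c,y]\in\Gamma_0(N)}\Bigl(\frac xy\Bigr)^{it}w_1\Bigl(\frac x{U_1}\Bigr)w_2\Bigl(\frac y{U_2}\Bigr)w_3\Bigl(\frac nX\Bigr)e^{i\lambda\varphi(n/X)},\qquad\lambda=\frac t{\sqrt X}.
\end{equation}
Here the $w_i$ are $E$-weights, and $\varphi$ is real with $\varphi^{(j)}\ll_jE^j$ for $j\ge1$. The trivial bound is $S\ll X^{1+\eps}/N$. Put $J=\max_i(1,U_i,1/(NU_i))$.

\begin{Le}\label{cusp}
For every $\sigma>0$ there is $\kappa>0$ such that $S\ll t^{-\kappa}X^{1+\eps}/N$ whenever $J\ge t^\sigma$, $\lambda\le t^{3/4}$ and $E\le t^\kappa$.
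\end{Le}

\begin{proof}
Inversion interchanges $x$ and $y$, so we may assume that $J=U_1$ or $J=1/(NU_1)$. Split the sum into orbits under left multiplication by $\mathsf n(j)$ in the first case, and by $\mathsf n^-(Nj)$ in the second, where $j\in\mathbb Z$. On an orbit that meets the support, $n$ runs through a progression with difference $\asymp X/J$. Moreover $x$ and $y$ are monotonic in $n$, and $x/y$ is proportional to $n^{\pm1}$. There are therefore $O(X^{1+\eps}/(NJ))$ such orbits, and on each of them the weight has variation $O(E)$.

If $\kappa$ is small, the phase has $m$-th derivative of size $\asymp tJ^{-m}$ in $j$, for $2\le m\le2+1/\sigma$. If $J\le t$, choose $m\ge2$ with $J^{-3/2}<tJ^{-m}\le J^{-1/2}$. If $J>t$, choose $m=2$. Van der Corput's $m$-th derivative test \cite[Theorems 5.9 and 5.13]{Ti} bounds the sum over the orbit by $O(EJt^{-\kappa'})$, with $\kappa'=\kappa'(\sigma)>0$.
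\end{proof}

\begin{Le}\label{key}
For every $\eta>0$ there is $\kappa>0$ such that $S\ll t^{-\kappa}X/N$ whenever $X\ge N^2t^\eta$, $t^\eta\le\lambda\le t^{3/4}$ and $E\le t^\kappa$.
\end{Le}

\begin{proof}
Let $\kappa_0$ be given by Lemma \ref{smooth} for $A=\lceil4/\eta\rceil$, and put $\sigma=\eta\kappa_0/10$. By Lemma \ref{cusp} we may assume that $J\le t^\sigma$. Put $\Gamma=\Gamma_0(N)$, $r=\sqrt X$, $\xi_i=r/p_i$ and
\[
\Omega_i=\{g_i:\ U_i/2\le x_i\le2U_i,\ r\le p_i\le2r,\ \theta_i\in\mathcal J_i\}.
\]

Let $\gamma$ occur in \eqref{S}, and take $p_1,p_2\in[r,2r]$ and $\theta_1\in\mathcal J_1$. The positive root $\theta$ in \eqref{prod} lies in $[1/3,3/2]$, so $\theta_2\in\mathcal J_2$. By \eqref{jac}, the corresponding $g_2$ fill a set of measure $c_0\sqrt{X/n}\,(1+O(1/X))$, with an absolute $c_0>0$. We average the term of $\gamma$ over this set, noting that $x/x_1$ and $y/x_2$ are $1+O(1/r)$. This gives
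\begin{equation}\label{fold}
c_0S=\int_{\Gamma\backslash G}\ \sum_{\substack{g_1\in\Gamma g\cap\Omega_1\\g_2\in\Gamma g\cap\Omega_2}}
\Bigl(\frac{x_1}{x_2}\Bigr)^{it}w_1\Bigl(\frac{x_1}{U_1}\Bigr)w_2\Bigl(\frac{x_2}{U_2}\Bigr)w_4\Bigl(\frac{\theta^2}{\xi_1\xi_2}\Bigr)e^{i\lambda F}dg+O\Bigl(\frac{EX^{1+\eps}}{Nr}\Bigr),
\end{equation}
where $w_4(v)=\sqrt v\,w_3(v)$ and, exactly,
\[
F=r\log\frac{1-\xi_1/(r\theta)}{1+\xi_2/(r\theta)}+\varphi\left(\Bigl(\frac\theta{\xi_1}-\frac1r\Bigr)\Bigl(\frac\theta{\xi_2}+\frac1r\Bigr)\right).
\]
Since $r\ge t^{\eta/2}$, this phase has the form required in Lemma \ref{smooth} when $\kappa\le\eta\kappa_0$.

Put $\Delta=t^{-\eta/4}$ and divide the $(\theta_i,\xi_i)$-plane into squares $\B$ of side $\Delta$. Let $\NN_i(g)$ be the number of points of $\Gamma g\cap\Omega_i$, and let $\NN_{i,\B}(g)$ be the number lying over $\B$. As $\Delta^2r\ge N$, Lemma \ref{pairs} gives
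\begin{equation}\label{L2}
\Delta^{-2}\int_{\Gamma\backslash G}\sum_\B\NN_{i,\B}^2\,dg\ll t^{\sigma+\eps}X/N.
\end{equation}
By Cauchy's inequality, $\|\NN_i\|_2^2$ satisfies the same bound.

Put $K=t^{4\sigma}$. Call $\B$ \emph{heavy} if $\NN_{i,\B}>K\Delta^2\NN_i$, and let $\NN_i'$ count the points over heavy squares. Then
\[
(\NN_i')^2\le\NN_i'\NN_i\le K^{-1}\Delta^{-2}\sum_\B\NN_{i,\B}^2 .
\]
By \eqref{L2} and Cauchy's inequality, the pairs containing such a point contribute $O(K^{-1/2}t^{\sigma+\eps}X/N)$ to \eqref{fold}.

Give each remaining point $(\theta_i,\xi_i)$ the mass $x_i^{\pm it}w_i(x_i/U_i)$. After division by a constant multiple of $K\NN_i$, these measures are $\Delta$-regular. By Lemma \ref{smooth}, their double sum is $O(K^2\NN_1\NN_2\lambda^{-\kappa_0})$. Hence the integral in \eqref{fold} is
\[
\ll t^{\sigma+\eps}\bigl(K^{-1/2}+K^2t^{-10\sigma}\bigr)X/N\ll t^{-\sigma+\eps}X/N.\qedhere
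\]
\end{proof}

\section{The convolution sum on average over the level}

Lemma \ref{key} says nothing when $X$ is close to both $N^2$ and $t^2$. This is the critical range for bounded weight.

\begin{Le}\label{average}
There is an absolute $\sigma>0$ with the following property. If $t/Q$ and $X/Q^2$ lie in $[Q^{-\sigma},Q^\sigma]$ and $w$ is a $Q^\sigma$-weight, then
\[
\sum_{Q\le N<2Q}\Bigl|\sum_n\tau_{N,t}(n)w(n/X)\Bigr|\ll XQ^{-\sigma}.
\]
\end{Le}

\begin{proof}
We choose small absolute constants $\sigma_2,\sigma_1,\sigma$ in this order, each much smaller than the one before. Put $H=\lfloor Q^{\sigma_2}\rfloor$ and $\ell=\lfloor Q^{\sigma_1}\rfloor$.

The inner sum is the sum of $(a/d)^{it}w(ad/X)$ over the positive solutions of $ad+1=Nbc$. Localize smoothly to $a\asymp A$ and $d\asymp D$, where $AD\asymp X$. By symmetry and conjugation we may assume that $A\le D$. It suffices to bound each dyadic piece by $Q^{2+O(\sigma)}\ell^{-1/2}$.

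\medskip\noindent\emph{Case 1: $A\le Q/\ell$.}
Put $m=bc$ and $M=X/Q$. Then $(a/d)^{it}=a^{2it}(Nm-1)^{-it}$ and $m\equiv\overline N\pmod a$. Separate the variables $a,N,m$, at a cost $Q^{O(\sigma)}$, and write $\beta_m=\tau(m)m^{-it}w_1(m/M)$. Each class modulo $a$ contains $O(Q/A)$ values of $N$. By Cauchy's inequality, the piece is at most
\[
Q^{1+O(\sigma)}\Bigl(\sum_{a\asymp A}\frac1{\phi(a)}\sum_{\psi\bmod a}\Bigl|\sum_m\beta_m\psi(m)\Bigr|^2\Bigr)^{1/2},
\]
where $\psi$ runs over Dirichlet characters. By the large sieve \cite[Theorem 7.13]{IK}, the characters of conductor greater than $\ell$ contribute $O(Q^\eps(A+M/\ell)M)$ to the bracket. For the others we apply Mellin inversion and move to the critical line; a possible residue is negligible. The bound $L(1/2+iu,\psi)\ll(q(1+|u|))^{3/16+\eps}$ for primitive $\psi$ modulo $q$ \cite{HB} shows that they contribute $O(\ell^{O(1)}Q^{7/4})$. This settles Case 1.

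\medskip
From now on $Q/\ell<A\le D\ll Q\ell^2$. Localize $b$ and $c$ as well. By symmetry we may assume that $b\asymp B$ with $B\ll\ell Q^{1/2}$. Separation of variables, again at a cost $Q^{O(\sigma)}$, will give coefficients
\[
f(a)=a^{it}w_1(a/A),\qquad g(d)=d^{-it}w_2(d/D),
\]
where $w_1,w_2$ are $\ell$-weights.

\medskip\noindent\emph{Case 2: $B\ge\ell$.}
Put $C=Nc$ and $\mathcal F(m)=\sum_{ad+1=m}f(a)g(d)$. By the divisor bound it suffices to estimate $\mathcal T=\sum_C|\sum_bw_0(b/B)\mathcal F(bC)|$. The inequalities of Cauchy and van der Corput give
\begin{equation}\label{vdc}
\mathcal T^2\ll\frac X\ell\Bigl(X^{1+\eps}+\sum_{1\le h<\ell}\sum_{b\asymp B}|\Sigma_{b,h}|\Bigr),\qquad
\Sigma_{b,h}=\sum_{C\ge1}\mathcal F(bC)\overline{\mathcal F(b'C)},
\end{equation}
where $b'=b+h$. The equations $ad+1=bC$ and $a'd'+1=b'C$ have an integer solution $C$ if and only if
\[
\det\mathsf M=h,\qquad a'd'\equiv ad\pmod h,\qquad\text{where }\mathsf M=\begin{pmatrix}d&-d'\\ba'&-b'a\end{pmatrix}.
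\]
Allowing all signs of $a,d,a',d'$, the set of these matrices is left invariant under $\Gamma=\Gamma_0(bb'h)\cap\Gamma(h)$. It consists of $h^{O(1)}$ orbits. Indeed, the integral matrices of determinant $h$ form $O(h^2)$ orbits of $\mathrm{SL}_2(\mathbb Z)$. If two of our matrices differ by $\gamma\in\mathrm{SL}_2(\mathbb Z)$, then $bb'\mid h\gamma_{21}$, and such $\gamma$ form $h^{O(1)}$ cosets of $\Gamma$.

Put $g_0=h^{-1/2}\mathsf M\,\mathsf a(b')=[x,\ast,y]$. Then
\[
x=\frac d{ba'},\qquad y=\frac a{ba'},\qquad n=\frac{b'ad}h,\qquad\frac{ad'}{da'}=bb'y^2\Bigl(1+\frac1n\Bigr).
\]
If $\mathsf M_1$ is another of our matrices, the upper right entry of $h\mathsf M^{-1}\mathsf M_1$ is divisible by $b'$, and the lower left entry by $b$. Hence $g_0^{-1}\Gamma g_0\subset\mathcal G(bb',h)$.

The displayed relations express $a,d,a',d'$ smoothly in terms of $x,y,n$. Separate these three variables and apply Lemma \ref{mixing} to each orbit, with
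\[
q=bb',\quad t_1=0,\quad t_2=-2t,\quad U_1\asymp\frac D{AB},\quad U_2\asymp\frac1B,
\]
and with $X'\asymp BX/h$ in place of $X$. Here $J\ll\ell^{O(1)}$, $T_1\asymp B^2$ and $T_2\ll\ell^2Q$. So $X'/(T_1T_2)\gg\ell^{-O(1)}Q^{1/2}$, and we get $\Sigma_{b,h}\ll\ell^{O(1)}Q^{-1/80}X/B$. By \eqref{vdc}, $\mathcal T\ll X^{1+\eps}\ell^{-1/2}$.

\medskip\noindent\emph{Case 3: $B<\ell$.}
Now put $C=Nb\asymp C_0=QB$. The weight in $c=(ad+1)/C$ is included in the separation of variables. We must estimate
\[
\mathcal T=\sum_{C\asymp C_0}\Bigl|\sum_aF_C(a)\Bigr|,\qquad F_C(a)=f(a)\sum_{d:\ ad\equiv-1\ (C)}g(d).
\]
Let $\tilde w$ be a smooth majorant for the range of $C/C_0$. As before,
\[
\mathcal T^2\ll\frac{C_0A}H\sum_{0\le h<H}|\Sigma_h|,\qquad\Sigma_h=\sum_C\tilde w(C/C_0)\sum_aF_C(a+h)\overline{F_C(a)}.
\]
For $h\le\sqrt H$ we use the trivial bound $\Sigma_h\ll\ell^{O(1)}Q^2$. For the other $h$ we shall prove that
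\begin{equation}\label{goal}
\Sigma_h\ll H^{O(1)}Q^{2-\kappa}
\end{equation}
with an absolute $\kappa>0$. By the choice of $\sigma_2$ and $\sigma_1$, this gives $\mathcal T\ll Q^2/\ell$.

Apply Poisson summation to $f(a+h)\overline{f(a)}$ in each class modulo $C$. The phase $t\log(1+h/a)$ has derivative of size $th/A^2$, and $H^{1/3}\ll th/A\ll H^{4/3}$. So the frequency $m=0$ and the frequencies $|m|>H^2$ are negligible. It suffices to prove \eqref{goal} for the sums
\begin{equation}\label{twisted}
\sum_C\omega(C/C_0)\sum_{\substack{0<a<C\\(a,C)=1}}e\Bigl(\frac{ma}C\Bigr)\sum_{ad\equiv(a+h)d'\equiv-1\ (C)}\overline{g(d)}g(d'),\qquad1\le|m|\le H^2,
\end{equation}
where $\omega$ has the support of $\tilde w$ and $\omega,\omega'\ll H^{O(1)}$.

Let $u_1/y_1<a/C<u_2/y_2$ be consecutive Farey fractions of order $R=\lfloor\sqrt Q\rfloor$. Put
\[
z_1=ay_1-Cu_1,\qquad z_2=Cu_2-ay_2,\qquad\text{so that}\quad C=y_1z_2+y_2z_1.
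\]
The pairs $(a,C)$ with $C>R$ correspond bijectively to the pairs of primitive vectors $y,z$ with positive entries such that $y_1,y_2\le R<y_1+y_2$.

If $ad\equiv-1\pmod C$, then $v=(dz_1+y_1)/C$ and $v'=(dz_2-y_2)/C$ are integers with $vz_2-v'z_1=1$. As $d$ runs through its class modulo $C$, the number $v$ runs through the class of $\overline{z_2}$ modulo $z_1$. Hence
\[
\sum_d\overline{g(d)}=C^{it}\,\Xi\Bigl(z;C,\frac{y_1}{Cz_1}\Bigr),\qquad
\Xi(z;C,s)=\sum_{vz_2\equiv1\ (z_1)}\Bigl(\frac v{z_1}-s\Bigr)^{it}\overline{w_2}\Bigl(\frac CD\Bigl(\frac v{z_1}-s\Bigr)\Bigr).
\]
The same holds for $d'$, with $z$ replaced by $z'=z+h(y_1,-y_2)$; both sides vanish if $z'$ is not primitive. The factors $C^{\pm it}$ cancel in \eqref{twisted}. Also
\[
e(ma/C)=e(-m\overline{y_2}/y_1)+O(|m|/(y_1y_2)).
\]

Let $2\le V\le R$. For a given $y_1$ there are at most $y_1$ values of $y_2$, and conversely. Moreover $z_1\ll C_0/y_2$ and $z_2\ll C_0/y_1$. It follows that the terms with $\min(y_1,y_2,z_1)\le R/V$ contribute $O(H^{O(1)}Q^2/V)$. We discard them. In the other terms $z_1,z_2\ll C_0V/R$, and we impose this as a condition on $z$.

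Put $\varrho=Q^{-1/13}$ and confine $z$ and $z'$ to squares of side $\varrho R$. There are $(HV)^{O(1)}\varrho^{-4}$ pairs of squares. On each pair, the quantities $C/Q$, $Qy_1/(Cz_1)$ and $Qy_1/(Cz_1')$ vary by at most $(HV)^{O(1)}\varrho$. The functions $\Xi$, $Q\,\partial_C\Xi$ and $Q^{-1}\partial_s\Xi$ are $\ll(HV)^{O(1)}$. So we may freeze the three quantities on each pair, with a total error $(HV)^{O(1)}\varrho Q^2$.

What remains on a pair of squares is a convolution
\[
\sum_{y,z}\alpha_1(z)\,\alpha_2\bigl(z+h(y_1,-y_2)\bigr)\,\mathcal K(y),\qquad\|\alpha_1\|_2\|\alpha_2\|_2\ll(HV)^{O(1)}\varrho^2Q.
\]
Here $\mathcal K(y)=e(-m\overline{y_2}/y_1)$ for coprime $y_1,y_2$ with $R/V<y_1,y_2\le R<y_1+y_2$, and $\mathcal K(y)=0$ otherwise. Completing the sum over $y_2$ and using Weil's bound, we get
\[
\sup_{\vartheta\in\mathbb R^2}\Bigl|\sum_y\mathcal K(y)e(\vartheta\cdot y)\Bigr|\ll\sum_{y_1\le R}(m,y_1)^{1/2}y_1^{1/2+\eps}\ll HQ^{3/4+\eps}.
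\]
This is where we need $m\ne0$. By Plancherel's theorem, \eqref{twisted} is
\[
\ll H^{O(1)}Q^2\Bigl(V^{-1}+V^{O(1)}\bigl(\varrho+\varrho^{-2}Q^{-1/4+\eps}\bigr)\Bigr).
\]
Taking for $V$ a small absolute power of $Q$ proves \eqref{goal}.
\end{proof}

\section{Proof of Theorem \ref{T1}}

For bounded $t$ the theorem follows from Lemmas \ref{formula} and \ref{kernel}(b), so let $t$ be large. Put $Y=t/N\ge t^{\eta/(1+\eta)}$. For dyadic $X\gg N$ write $\lambda=t/\sqrt X$ and
\[
\mathcal S_k(X)=\sum_n\frac{\tau_{N,t}(n)}{\sqrt n}I_\nu(n)w_0(n/X).
\]
If $k\ge2$, the ranges $\lambda<\nu/6$ contribute $O(t^3e^{-\nu/6})$ in total, by Lemma \ref{kernel}(b).

Let $\lambda\ge\nu/6$. The values of $z=2t/\sqrt n$ that occur have spacing $\asymp\lambda N/X$. So Lemma \ref{kernel}(c) gives
\begin{equation}\label{triv}
\mathcal S_k(X)\ll t^\eps Y\lambda^{-3/2}+\mathcal E,\qquad\mathcal E=k^{-1/3}N^{-1/2+\eps}.
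\end{equation}
The term $\mathcal E$ comes from the $z$ nearest to $\nu$, and is present only if $\lambda\asymp k$.

If also $Y^{1/2}\le\lambda\le Y^{3/4}$, then $X/N^2=(Y/\lambda)^2\ge Y^{1/2}$, and Lemma \ref{key} is available. Let $E_0$ be a sufficiently small power of $t$, and smoothly remove the terms with $|z/\nu-1|\ll1/E_0$. By Lemma \ref{kernel}(c) they contribute $O(t^\eps E_0^{-3/4}Y\lambda^{-3/2}+\mathcal E)$. To the other terms we apply Lemma \ref{kernel}(d), extending the phase by means of a slightly wider cutoff. Up to an error $O(E_0^{O(1)}Y\lambda^{-2})$, we get $O(\log^2t)$ sums \eqref{S} with $E=E_0^{O(1)}$, each multiplied by $O(E(X\lambda)^{-1/2})$. So in this range $t^\eps$ may be replaced in \eqref{triv} by $Y^{-\kappa_1}$, with $\kappa_1=\kappa_1(\eta)>0$. We may assume that $\kappa_1$ is at most the exponent $\kappa$ of Lemma \ref{key}.

Put $\delta=\min(\kappa_1/3,1/100)$ and $\Lambda=Y^{2/3-2\delta}$. The two estimates give
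\begin{equation}\label{dyad}
\mathcal S_k(X)\ll\Lambda/\lambda+\mathcal E\qquad\text{for }\lambda\ge\max(\Lambda,\nu/6),
\end{equation}
again with $\mathcal E$ present only if $\lambda\asymp k$. Put $K=Y^{1/3-\delta/2}$. There are three cases.

\medskip\noindent\emph{Case 1: $k\ge\Lambda$.}
Summing \eqref{dyad} in \eqref{V} gives $V_1\ll\Lambda/k+\mathcal E$, as required.

\medskip
In the other two cases the main terms are $O(\log t)$. So it suffices to show that $kM_{2k}(N;t)\ll Y^{2/3-\delta+\eps}$, and then to decrease $\delta$.

\medskip\noindent\emph{Case 2: $K<k<\Lambda$.}
Put $H=\Lambda Y^{\delta/2}/k$, so that $Y^{\delta/2}\le H\le kY^{-\delta/2}$. By positivity,
\[
M_{2k}(N;t)\le\sum_j\chi(j/H)M_{2k+2j}(N;t).
\]
We apply \eqref{V} to each term. By \eqref{dyad}, the main terms and the ranges $\lambda\ge\Lambda$ contribute $O(H\log t)$. The ranges $\lambda<k/10$ are negligible.

For $k/10\le\lambda<\Lambda$, the sum over $j$ inserts in the integral $I_\nu(n)$ the factor $\sum_j(-1)^j\chi(j/H)e^{-2ij\theta}$. Its $l$-th derivative is $O_{l,B}(H^{l+1}(1+H|\cos\theta|)^{-B})$. So we may restrict smoothly to $|\cos\theta|\le Y^{\delta/4}/H$. As $z\ll kHY^{-\delta/2}$, the phase has derivative $-\nu(1+O(Y^{-\delta/4}))$ there, and its higher derivatives are $O(kH)$. Each partial integration gains a factor $H/k$, so these ranges are negligible too. Hence $M_{2k}(N;t)\ll H\log t$.

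\medskip\noindent\emph{Case 3: $k\le K$.}
We use the approximate functional equation \cite[Theorem 5.3 and Proposition 5.4]{IK}, whose proof applies to any pair of forms related by the Fricke involution. That involution and conjugation of the coefficients both preserve orthonormality. The tails are negligible by Petersson's formula. It therefore suffices to prove
\begin{equation}\label{Df}
\frac{\Gamma(2k)}{(4\pi)^{2k}}\sum_{f\in O_{2k}(N)}|D_f|^2\ll K^2t^\eps,\qquad D_f=\sum_m\rho_f(m)m^{-k+it}w(m/L),
\end{equation}
for $1$-weights $w$ and $1\ll L\le\sqrt N\,t^{1+\eps}$.

Let $\Gamma=\Gamma_0(N)$. Each $f$ generates a discrete series representation in $L^2(\Gamma\backslash G)$, with Kirillov model $L^2(\mathbb R_+,dy/y)$. A smooth vector $v$ corresponds to the function $f_v$ with
\[
f_v(\mathsf n(x)\mathsf a(y))=\sum_m\rho_f(m)m^{-k}v(my)e(mx).
\]
The form $f$ itself corresponds to $y^ke^{-2\pi y}$. So for fixed $v$ the functions $f_v$ are orthogonal, and $\|f_v\|^2\asymp\|v\|^2(4\pi)^{2k}/\Gamma(2k)$.

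The generator of $\mathsf n^-$ acts as an absolute constant times $y\,d^2/dy^2-k(k-1)/y$. Take $v(y)=\chi(K(y-1))$ and $v_\theta=\mathsf n^-(\theta)v$. Since $k\le K$, we have $\|v_\theta-v\|\ll K^2|\theta|\,\|v\|$. With $\psi(\theta)=\chi(CK^2\theta)$ for a large constant $C$, the integral $\mathcal I=\int\psi(\theta)\langle v_\theta,v\rangle\,d\theta$ thus satisfies $|\mathcal I|\gg K^{-3}$. Define
\[
\Psi([x,c,\theta])=\frac{\psi(\theta)}{c^2}\int_0^\infty m^{-it}\,\overline w\Bigl(\frac mL\Bigr)v\Bigl(\frac m{c^2}\Bigr)e(mx)\,dm,\qquad\Theta(g)=\sum_{\gamma\in\Gamma}\Psi(\gamma g).
\]
Unfolding and Fourier inversion give $\int_{\Gamma\backslash G}f_v(g\mathsf w^{-1})\overline{\Theta(g)}\,dg=\mathcal ID_f/2$. By Bessel's inequality, the left side of \eqref{Df} is $O(K^5\|\Theta\|^2)$. It remains to show that
\begin{equation}\label{Theta}
\|\Theta\|^2=\sum_{\gamma\in\Gamma}\int_G\Psi(\gamma g)\overline{\Psi(g)}\,dg\ll K^{-3}t^\eps .
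\end{equation}

By Poisson summation and Parseval's identity, the translations $\gamma=\mathsf n(j)$ contribute
\[
\int\psi^2d\theta\ \sum_m|w(m/L)|^2\int v(m/c^2)^2c^{-3}dc\ll K^{-3}.
\]

For the other $\gamma$, put $r=t/(2\pi)$ and $U=r/L$, and apply stationary phase at $m=r/x$. The expansion proceeds in powers of $K^2/t\le t^{-1/3}$. It writes $\Psi$ as a bounded sum of functions
\[
t^{-1/2}x^{it}w_1(x/U)\,\omega(c^2x)\,\psi(\theta),
\]
where $w_1$ is a $1$-weight and $\omega\ll1$ is supported in $r(1+O(1/K))$. The remainder is $O(t^{-B}(1+|x|)^{-2})$ for any prescribed $B$, and is supported where $c^2\asymp L$ and $|\theta|\le1$. Modulo translations, an orbit $\Gamma g$ has $O(L)$ points in that region. So the remainder contributes negligibly.

Each single $\gamma$ now contributes $O(K^{-3})$. The elements that satisfy \eqref{small} and are not translations number $O(1+1/(NU))=O(t^\eps)$. All other contributing elements have $x,y>0$ and $n\ll r^2K^{-4}$.

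Consider those with $n\asymp X$, so that $\lambda\gg K^2$. Use the first form of \eqref{jac}, and fix the root $\theta$ and the variables $p_1,p_2,\theta_1$. These variables range over a set of measure $O(r^2K^{-4})$. Then $\theta$ is a function of $n$, and \eqref{prod} gives
\[
(x_1/x_2)^{it}=(x/y)^{it}e^{i\lambda\varphi(n/X)},\qquad\varphi^{(j)}\ll_j1.
\]
We replace $x_1,x_2$ by $x,y$ in the weights, with an error $O(X^{-1/2})$ in each term. The factor $\psi(\theta_1+\theta)$ and the density in \eqref{jac}, multiplied by $r\sqrt X$, have bounded derivatives in $n/X$. So this range contributes
\[
\ll K^{-4}X^{-1/2}\bigl(\sup|S|+X^{1/2+\eps}/N\bigr)
\]
to \eqref{Theta}, where $S$ runs over sums \eqref{S} with $E=1$. If $\lambda>Y^{3/4}$, the trivial bound gives $X^{-1/2}S\ll t^\eps Y/\lambda\ll K$. Otherwise Lemma \ref{key} gives $X^{-1/2}S\ll Y^{1-\kappa_1}K^{-2}\ll K$. This proves \eqref{Theta}, and with it Theorem \ref{T1}.

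\section{Proof of Theorem \ref{T2}}

Suppose first that $k\ge Q^{1/2}$. If $t\le N^{5/4}$, then \eqref{old} gives $V_1\ll k^{-1/2+\eps}$. Otherwise we apply Theorem \ref{T1} with $\eta=1/4$, and call its exponent $\delta_1$. Since $t/N\le k^{3/2+7\delta/2}$, we get $V_1\ll k^{-\delta_1}+k^{-1/3}$ when $\delta$ is small. This proves the theorem in this case.

Now let $k<Q^{1/2}$. It suffices to find an absolute $\delta_0>0$ such that
\[
\sum_{Q\le N<2Q}|V_1(k,N;t)|\ll Q^{1-\delta_0}\qquad\text{for }t\le Q^{1+\delta_0}.
\]
Let $\sigma$ be as in Lemma \ref{average}, and take $\delta_0$ sufficiently small in terms of $\sigma$. By \eqref{old} we may assume that $t\ge Q^{1-2\delta_0}$.

By Lemmas \ref{formula} and \ref{kernel}(b), formula \eqref{V} holds for every $k\ge1$ with the factor $\beta(n/P)$ and an error $O(Q^{\eps-1})$. Divide the sum into $O(\log Q)$ dyadic pieces $n\asymp X$. By Lemma \ref{kernel}(a), each piece is $O(X^{1/2+\eps}/N)$ and has the form
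\[
\frac tX\sum_n\tau_{N,t}(n)w(n/X),
\]
where $w$ is a $(1+t/\sqrt X)$-weight. For $X\le Q^3$ this weight does not depend on $N$. We distinguish three ranges.
\begin{enumerate}
\item If $X<Q^{2-\sigma}$, the piece is $O(Q^{-\sigma/2+\eps})$ for each $N$.
\item If $Q^{2-\sigma}\le X\le Q^{2+\sigma}$, the sum over $N$ of its absolute value is $O(tQ^{-\sigma})$, by Lemma \ref{average}.
\item If $X>Q^{2+\sigma}$, the piece is $t/X$ times $O(\log^2Q)$ sums \eqref{S} with $\varphi=0$ and $E=1$. If $J\ge t^{\sigma/200}$, we apply Lemma \ref{cusp}. Otherwise we apply Lemma \ref{mixing} with $\Gamma=\Gamma_0(N)$, $g_0=1$, $h=1$ and $t_1=t_2=t$, noting that $X/(T_1T_2)\gg Q^{\sigma/2}$. In both cases the piece is $O(tQ^{-1-\kappa})$ for each $N$, where $\kappa>0$ depends only on $\sigma$.
\end{enumerate}
Adding these estimates, we obtain
\[
\sum_{Q\le N<2Q}|V_1(k,N;t)|\ll Q^{1+\eps}\bigl(Q^{-\sigma/2}+Q^{\delta_0-\sigma}+Q^{\delta_0-\kappa}\bigr)\ll Q^{1-\delta_0}.
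\]
This proves Theorem \ref{T2}.

\end{document}
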